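\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nota}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\vep}{\varepsilon}
\newcommand{\sys}{\operatorname{sys}}

\title[Genericity on curves in strata]{Genericity on curves in arbitrary strata of translation surfaces}
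\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fr\k{a}czek, Shi and Ulcigrai proved that almost every point of a non-degenerate $C^1$-curve of affine lattices is Birkhoff generic, and left open the corresponding problem for curves of translation surfaces. We extend their theorem to every stratum. If a $C^1$-curve is tangent to horocycles modulo the stable foliation, then almost every point on it is Birkhoff generic for the smallest affine invariant submanifold meeting its stable leaf. Almost every point is also Oseledets generic for the whole Kontsevich--Zorich cocycle. For curves whose real period class $x$ satisfies $\langle x,x'\rangle\neq0$ the tangency condition is necessary as well, and it is equivalent almost everywhere to unique ergodicity. We give applications to interval exchanges on the Mahler curve, to curves in orbit closures of rank one, and to $C^1$-perturbations of horocycles.
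\end{abstract}

\maketitle

\section{Introduction}

This paper studies the orbit, under the Teichm\"uller flow, of a typical point on a curve of translation surfaces. Fr\k{a}czek, Shi and Ulcigrai \cite[Theorem 2.1]{FSU} showed that such an orbit equidistributes for non-degenerate $C^1$-curves in the space of affine lattices. Up to a null set, that space is the stratum $\cH(0,0)$ of tori with two marked points. They pointed out in \cite[\S1.4]{FSU} that finding a criterion of this kind for general curves of translation surfaces was an open problem. We give a criterion which holds in every stratum and contains their theorem. Our two main results, on Birkhoff and on Oseledets genericity, are Theorems~\ref{thm:B} and~\ref{thm:O} in \S\ref{sec:results}.

We first describe three consequences. In them, \emph{generic} means both Birkhoff generic and Oseledets generic for the Kontsevich--Zorich cocycle on the whole absolute cohomology. The periods of a curve $\gamma$ are written $x(s)+iy(s)$, and $\langle\cdot,\cdot\rangle$ is the intersection form.

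\subsection{Interval exchanges on the Mahler curve}
For $d\ge2$ and $s>0$, consider the interval exchange which reverses the order of $d$ intervals of lengths $s,s^2,\dots,s^d$. Minsky and Weiss \cite[Theorem 1.3]{MW} proved that it is uniquely ergodic for a.e.\ $s$. To suspend it, form the polygon whose upper boundary consists of the vectors $(s^i,d+1-2i)$, $1\le i\le d$, and whose lower boundary consists of the same vectors in reverse order. Glue corresponding sides, rescale the vertical coordinate to get area one, and call the resulting surface $q_s$.

\begin{thm}\label{thm:mahler}
For a.e.\ $s>0$ the surface $q_s$ is generic for the Masur--Veech measure of its stratum component.
\end{thm}

\subsection{Curves in orbit closures of rank one}
An $SL_2(\R)$-orbit closure is given locally by conditions $x,y\in L$, with $L$ a subspace of the real relative cohomology. It has \emph{rank one} if $L$ projects onto a plane in absolute cohomology. Examples are the loci of branched covers of tori, of any degree and with any number of branch points, and the eigenform loci in genus two. Double covers of tori branched over two points are treated in \cite[Theorem 2.11]{FSU}.

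\begin{thm}\label{thm:rankone}
Let $\gamma$ be a real-analytic curve in an orbit closure $\cM$ of rank one, and suppose that the classes $x(s)$ span $L$. Then $\gamma(s)$ is generic for the affine measure of $\cM$ for a.e.\ $s$.
\end{thm}

\subsection{Perturbations of horocycles}
Chaika and Eskin \cite{CE} proved almost everywhere genericity on rotation orbits, or equivalently on horocycles. A horocycle satisfies $x'=y$. The next result shows that their conclusion survives $C^1$-perturbation. It also shows that one uniquely ergodic surface on a curve can force genericity on a whole arc.

\begin{thm}\label{thm:pert}
Let $\gamma$ be a $C^1$-curve in any stratum. Suppose that one of the following holds at $s_0$.
\begin{itemize}
\item[(i)] For some $\kappa<1$, every saddle connection $\delta$ of $\gamma(s_0)$ satisfies
\[|x'(s_0)(\delta)-y(s_0)(\delta)|\le\kappa\cdot\operatorname{length}(\delta).\]
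\item[(ii)] $\langle x(s_0),x'(s_0)\rangle\ne0$, and the vertical flow on $\gamma(s_0)$ is uniquely ergodic and has no saddle connection.
\end{itemize}
Then for a.e.\ $s$ near $s_0$ the surface $\gamma(s)$ is generic for an affine measure.
\end{thm}

\subsection{Outline and structure of the paper}
The three theorems rest on one condition on the velocity of the curve. Moving a surface inside its stable leaf does not change its vertical foliation. We ask that such a move can make the velocity tangent to a horocycle. This is a geometric form of the positivity condition that Minsky and Weiss \cite{MW} introduced to prove recurrence, and hence unique ergodicity, along curves. Fr\k{a}czek \cite{Fr} later derived from their work a recurrence criterion suited to billiards. We show that the condition gives equidistribution, and we identify the limit.

In \S\ref{sec:results} we state the main theorems and prove the geometric lemmas needed to apply them. The applications are deduced in \S\ref{sec:appl}. Birkhoff genericity is proved in \S\ref{sec:B} and Oseledets genericity in \S\ref{sec:O}.

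\section{Genericity along curves in strata}\label{sec:results}

\begin{nota}
We write $|\cdot|$ for absolute value, for Lebesgue measure on $\R$ and for the length of a saddle connection. We put
\[a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_r=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad P=\{a_tu_r:t,r\in\R\}.\]
\end{nota}

\subsection{Background on translation surfaces}
Let $M$ be a closed oriented surface of genus $g\geq 1$ and $\Sigma\subset M$ a finite non-empty set. Let $\cH$ be a connected component of a stratum of area one translation surfaces with singular set $\Sigma$. Marked points are allowed. As is customary, we use the results on orbit closures quoted below also with marked points, a case which reduces to the unmarked one by taking covers branched over $\Sigma$. Write $\cH=\cT/\Gamma$, where $\cT$ is the corresponding Teichm\"uller space and $\Gamma$ the mapping class group. Curves are taken in $\cT$, and we use the same symbol for a point of $\cT$ and its image in $\cH$.

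Let $V=H^1(M,\Sigma;\R)$ and $H^1=H^1(M;\R)$. Let $p:V\to H^1$ be the natural map and $\langle v,w\rangle=\int_Mp(v)\wedge p(w)$. The real and imaginary periods $q\mapsto(x(q),y(q))$ give a local diffeomorphism from $\cT$ to $\{(x,y)\in V^2:\langle x,y\rangle=1\}$. In these coordinates
\[a_t(x,y)=(e^tx,e^{-t}y),\qquad u_r(x,y)=(x+ry,y).\]

The $SL_2(\R)$-orbit closures are the \emph{affine invariant submanifolds} \cite{EMM}. The preimage $\widetilde\cN\subset\cT$ of such a submanifold $\cN$ is locally a finite union of sets $\{x,y\in L\}$. We call the countably many subspaces $L\subset V$ which occur the \emph{tangent subspaces} of $\cN$. The set $\cN$ is the support of its affine probability measure $\nu_\cN$, which is ergodic for $a_t$. We use the following theorem of Eskin, Mirzakhani and Mohammadi (\cite{EM} and \cite[Proposition 2.16]{EMM}).

\begin{thm}\label{thm:EM}
There are countably many affine invariant submanifolds in $\cH$. Every $P$-invariant probability measure on $\cH$ has the form $\sum_\cN c_\cN\nu_\cN$ with $c_\cN\ge0$.
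\end{thm}

A \emph{limit measure} of $q$ is a weak$^*$ accumulation point, as $T\to\infty$, of the measures $\frac1T\int_0^T\delta_{a_tq}\,dt$ on $\cH$. The point $q$ is \emph{Birkhoff generic} for $\nu_\cN$ if $\nu_\cN$ is its only limit measure. We call $q$ \emph{recurrent} if $a_tq$ visits some compact subset of $\cH$ at arbitrarily large times. We call $q$ \emph{uniquely ergodic} if it has no vertical saddle connection and area is the only probability measure invariant under its vertical flow. By Masur's criterion \cite{Ma}, recurrent surfaces are uniquely ergodic.

The map $x:\cT\to V$ is a submersion. The \emph{stable leaf} $W^s(q)$ is the connected component of $q$ in its fibre. Covering a path in a leaf by finitely many submersion charts gives the following fact.
\begin{itemize}
\item[(W)] If $q_1\in W^s(q)$, then a point near $q$ and a point near $q_1$ which have the same $x$ lie in the same stable leaf.
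\end{itemize}

\subsection{Birkhoff genericity}
\begin{de}
A tangent vector $(\dot x,\dot y)$ at $q\in\cT$ is \emph{horocyclic} if $\dot x=c\,y(q_1)$ for some $q_1\in W^s(q)$ and $c\ne0$.
\end{de}
The constant $c$ is then the value of the $1$-form
\[\theta(\dot x,\dot y)=\langle x(q),\dot x\rangle.\]

\begin{thm}\label{thm:B}
Let $\gamma:I\to\cT$ be a $C^1$-curve. For a.e.\ $s\in I$ such that $\gamma'(s)$ is horocyclic, the following holds. Among the affine invariant submanifolds which meet $W^s(\gamma(s))$ there is a smallest one, $\cN(s)$, and $\gamma(s)$ is Birkhoff generic for $\nu_{\cN(s)}$.
\end{thm}

\begin{cor}\label{cor:nondeg}
Suppose that $\gamma$ lies in an affine invariant submanifold $\cM$ and that $x(s)$ lies in a fixed tangent subspace $L$ of $\cM$. If $\{s:x(s)\in L'\}$ is null for every proper subspace $L'\subset L$, then $\cN(s)=\cM$ for a.e.\ $s$ with $\gamma'(s)$ horocyclic.
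\end{cor}
\begin{proof}
By minimality $\cN(s)\subset\cM$. If the inclusion is strict, then $x(s)$ lies in a tangent subspace of $\cN(s)$, whose dimension is less than $\dim L$. Only countably many such subspaces occur.
\end{proof}

\begin{rem}\label{rem:FSU}
Theorem~\ref{thm:B} contains \cite[Theorem 2.1]{FSU}. The curve considered there is the torus $\R^2/u_s\Z^2$ marked at $0$ and $(\varphi(s),0)$. It has $x=(1,s,\varphi(s))$, $y=(0,1,0)$ and $\theta(\gamma')=1$. The hypothesis on $\varphi$ says that $1,s,\varphi(s)$ are linearly independent over $\Q$ for a.e.\ $s$. For these $s$ the surface is uniquely ergodic, so $\gamma'(s)$ is horocyclic by Lemma~\ref{lem:horo} below. The proper affine invariant submanifolds of $\cH(0,0)$ are the torsion loci, and their tangent subspaces are rational planes. Hence $\cN(s)=\cH(0,0)$.
\end{rem}

In homogeneous spaces the theorem of \cite{FSU} has several counterparts. These include the work of Shi \cite{S}, of Zhang \cite{Z} for affine lattices of higher dimension, of Solan and Wieser \cite{SW} for analytic curves in horospheres, and of Shah and Yang \cite{SY} for affine subspaces of horospheres. In general strata the genericity results known to us concern curves inside a single $SL_2(\R)$-orbit: the theorem of \cite{CE}, and its refinement \cite{AAEKMU} on the dimension of exceptional sets. For other curves, \cite{MW} and \cite{Fr} give recurrence.

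\subsection{Oseledets genericity}
Let $\|\cdot\|^H_q$ denote the Hodge norm on $H^1$ and on its exterior powers. For $0\ne\xi\in H^1$ the function $t\mapsto\log\|\xi\|^H_{a_tq}$ is $1$-Lipschitz \cite{Fo}. Put
\[\Lambda_k(t,q)=\sup\Big\{\|\xi\|^H_{a_tq}/\|\xi\|^H_q:0\ne\xi\in\textstyle\bigwedge^kH^1\Big\}.\]
Let $1=\lambda_1\ge\dots\ge\lambda_g\geq0$ be the $g$ largest Lyapunov exponents of the Kontsevich--Zorich cocycle for $\nu_\cN$. The point $q$ is \emph{Oseledets generic} for $\nu_\cN$ if
\[\lim_{t\to\infty}\tfrac1t\log\Lambda_k(t,q)=\lambda_1+\dots+\lambda_k\qquad(1\le k\le g).\]
Since the cocycle is symplectic, this says that all its singular values grow at the expected rates.

\begin{thm}\label{thm:O}
Let $\gamma:I\to\cT$ be a $C^1$-curve. For a.e.\ $s\in I$ such that $\gamma'(s)$ is horocyclic, $\gamma(s)$ is Oseledets generic for $\nu_{\cN(s)}$.
\end{thm}

Theorems 2.5 and 2.7 of \cite{FSU} assume that the curve is approximated by horocycles at an exponential rate and that almost all its points are Birkhoff generic. They apply to subbundles whose positive exponents have sum less than one, or which are symplectically orthogonal to $p(L)$. Theorem~\ref{thm:O} makes neither assumption and applies to all of $H^1$.

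Where $\theta$ does not vanish, the hypothesis of the two theorems is optimal.

\begin{cor}\label{cor:iff}
Let $\gamma:I\to\cT$ be a $C^1$-curve. For a.e.\ $s$ with $\theta(\gamma'(s))\ne0$ the following are equivalent:
\begin{itemize}
\item[(i)] $\gamma'(s)$ is horocyclic;
\item[(ii)] $\gamma(s)$ is Birkhoff and Oseledets generic for an affine measure;
\item[(iii)] $\gamma(s)$ is Birkhoff generic for an affine measure;
\item[(iv)] $\gamma(s)$ is uniquely ergodic.
\end{itemize}
The set of $s\in I$ satisfying \textup{(i)} is open.
\end{cor}

\begin{rem}
The condition $\theta\ne0$ cannot be dropped. Take a torus whose Teichm\"uller orbit is periodic, and move a second marked point horizontally. All but countably many of these surfaces are uniquely ergodic, and none is generic for an affine measure. We do not settle the separate question, raised in \cite{MW}, of exactly which curves consist almost entirely of uniquely ergodic surfaces.
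\end{rem}

\subsection{Horocyclic vectors and unique ergodicity}
We use the norm of Avila, Gou\"ezel and Yoccoz \cite{AGY}. For $v\in V\otimes\mathbb C$ it is
\[\|v\|_q=\sup_\delta|v(\delta)|/|\delta|,\]
where $\delta$ runs over the saddle connections of $q$. Let $d$ denote the induced path metrics on $\cT$ and $\cH$. It follows from the definition that a matrix $B\in SL_2(\R)$ acts as a $\|B\|^2$-Lipschitz map, and that
\begin{equation}\label{eq:norm}
e^{-t}\|v\|_q\le\|v\|_{a_tq}\le e^t\|v\|_q\qquad(v\in V,\ t\ge0).
\end{equation}
The norm depends continuously on $q$, and the metric it defines on the space of marked surfaces of arbitrary area is complete \cite[\S2.2.2]{AGY}. Along a path of length $l$ the norm of a fixed class changes by a factor at most $e^l$ \cite[Proposition 5.5]{AG}. If $\sys(q)$ is the length of a shortest saddle connection, then $\log\sys$ is $1$-Lipschitz \cite[Lemma 2.12]{AGY}. Hence bounded subsets of $\cH$ are relatively compact.

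\begin{lem}\label{lem:decay}
Suppose that $q$ has no vertical saddle connection, and let $v\in V$ satisfy $\langle x(q),v\rangle=0$. If $q$ is uniquely ergodic, or if $p(v)\in\R\,p(x(q))$, then $e^{-t}\|v\|_{a_tq}\to0$ as $t\to\infty$.
\end{lem}
\begin{proof}
Otherwise there are $\vep>0$, times $t_k\to\infty$ and saddle connections $\delta_k$ of $q$ with
\[\|v\|_q|\delta_k|\ge|v(\delta_k)|\ge\vep\big(e^{4t_k}x(\delta_k)^2+y(\delta_k)^2\big)^{1/2}\ge\vep|\delta_k|.\]
So the directions of the $\delta_k$, oriented upwards, tend to the vertical. No saddle connection is vertical, and only finitely many have length below a given bound. Hence $|\delta_k|\to\infty$. We get a contradiction by showing that $v(\delta_k)/|\delta_k|\to0$.

If $p(v)=c\,p(x)$, then $(v-cx)(\delta)$ depends only on the endpoints of $\delta$. Thus $v(\delta_k)=c\,x(\delta_k)+O(1)=o(|\delta_k|)$.

Now let $q$ be uniquely ergodic, and let $m$ be an accumulation point of the normalized length measures on the $\delta_k$. A straight segment crosses a small ball of radius $r$ about a point of $\Sigma$ in time at most $2r$, and the time between two such crossings is bounded below. Hence $m(\Sigma)=0$. The segments become long and vertical, so $m$ is invariant under the vertical flow and is therefore the area measure. Represent $v$ by a smooth closed form $\alpha$ vanishing near $\Sigma$. Then
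\[v(\delta_k)/|\delta_k|\to\int_M\alpha(\partial_y)\,dm=\int_Mdx\wedge\alpha=\langle x,v\rangle=0.\qedhere\]
\end{proof}

\begin{lem}\label{lem:horo}
A tangent vector $(\dot x,\dot y)$ at a point $q$ with periods $(x,y)$ is horocyclic in each of the following cases:
\begin{itemize}
\item[(i)] $\|\dot x-y\|_q<1$;
\item[(ii)] $\langle x,\dot x\rangle\ne0$ and $q$ is uniquely ergodic;
\item[(iii)] $\langle x,\dot x\rangle\ne0$, $q$ has no vertical saddle connection, and $p(\dot x)$ lies in the span of $p(x)$ and $p(y)$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $v=\dot x-y$. Starting from $q$, lift the segment $(x,y+\tau v)$, $0\le\tau\le1$, as far as possible to the space of marked surfaces of arbitrary area. The length $l(\tau)$ of the lift satisfies $l'\le\|v\|_qe^{l}$, so $l\le-\log(1-\|v\|_q)$. By completeness the lift reaches $\tau=1$. Dividing the imaginary part by the area turns it into a path in $W^s(q)$. At the end of this path the imaginary period is a positive multiple of $\dot x$.

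(ii), (iii) Being horocyclic is preserved by non-zero scalings and by the derivative of $a_t$. Scale so that $\langle x,\dot x\rangle=1$. Then Lemma~\ref{lem:decay} applies to $v=\dot x-y$. The vector $e^{-2t}Da_t(\dot x,\dot y)$ has real part $y(a_tq)+e^{-t}v$, so it satisfies (i) for large $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
Theorems~\ref{thm:B} and~\ref{thm:O} give (i)$\Rightarrow$(ii) almost everywhere, and (ii)$\Rightarrow$(iii) is trivial. Masur's criterion gives (iii)$\Rightarrow$(iv), and Lemma~\ref{lem:horo} gives (iv)$\Rightarrow$(i). Suppose that $x'(s_0)=c\,y(q_1)$ with $q_1\in W^s(\gamma(s_0))$ and $c\neq0$. For $s$ near $s_0$, the point near $q_1$ with periods $(x(s),x'(s)/\theta(\gamma'(s)))$ lies in $W^s(\gamma(s))$ by (W). This proves openness.
\end{proof}

For $t\ge0$ define a continuous function on $\cH$ by
\[\rho_t(q)=\sup\big\{e^{-t}\|v\|_{a_tq}:v\in V,\ \langle x(q),v\rangle=0,\ \|v\|_q=1\big\}.\]
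By \eqref{eq:norm}, Lemma~\ref{lem:decay} and Masur's criterion,
\begin{equation}\label{eq:rho}
\rho_t\le1,\qquad\rho_{t+t'}(q)\le\rho_t(q)\rho_{t'}(a_tq),\qquad\rho_t(q)\to0\ \text{ if $q$ is recurrent.}
\end{equation}

We will use the following observation twice. If $q$ is Birkhoff generic for $\nu_\cN$ and $O$ is an open set meeting $\cN$, then
\begin{equation}\label{eq:gaps}
a_{t_j}q\in O\quad\text{for some times }t_j\uparrow\infty\text{ with }t_{j+1}-t_j=o(t_j).
\end{equation}
Indeed, there is a continuous $\phi\ge0$ with compact support in $O$ such that $\int_0^T\phi(a_tq)\,dt\sim cT$ with $c>0$.

\begin{lem}\label{lem:leaf}
If $q$ is recurrent and $q'\in W^s(q)$, then $d(a_tq,a_tq')\to0$ in $\cT$. If $q$ is Birkhoff generic, or Birkhoff and Oseledets generic, for $\nu_\cN$, then so is $q'$.
\end{lem}
\begin{proof}
Join $q$ to $q'$ by a smooth path $q_\sigma$ in the leaf. Its velocity is $(0,v_\sigma)$, and $\langle x,v_\sigma\rangle=0$ because the area is constant. The image of the path under $a_t$ has length at most $\int\rho_t(q_\sigma)\|v_\sigma\|_{q_\sigma}d\sigma$. This is bounded in $t\geq0$, so every $q_\sigma$ is recurrent. The length therefore tends to $0$, by \eqref{eq:rho} and dominated convergence. In particular $q$ and $q'$ have the same limit measures.

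Let $q$ be Birkhoff generic, and apply \eqref{eq:gaps} with $O$ relatively compact. The Hodge norms at $a_{t_j}q$ and $a_{t_j}q'$ differ by a bounded factor. By the Lipschitz property, the Hodge norms at $a_tq$ and $a_tq'$ differ by a factor $e^{o(t)}$. This proves the last assertion.
\end{proof}

\section{Proofs of the applications}\label{sec:appl}

\begin{proof}[Proof of Theorem~\ref{thm:mahler}]
The sides of the polygon give a basis of $H_1(M,\Sigma;\Z)$. In the dual basis $x(s)=(s,\dots,s^d)$, and the formula for the area of the polygon gives $\langle v,w\rangle=\pm\sum_{i<j}(v_iw_j-v_jw_i)$. Hence
\[\langle x(s),x'(s)\rangle=\pm\sum_{i<j}(j-i)s^{i+j-1}\ne0.\]
For transcendental $s$ there is no vertical saddle connection. So $q_s$ is uniquely ergodic for a.e.\ $s$, by \cite[Theorem 1.3]{MW}, and the velocity is horocyclic at these $s$, by Lemma~\ref{lem:horo}(ii). A proper subspace contains $x(s)$ for only finitely many $s$. Now apply Theorems~\ref{thm:B} and~\ref{thm:O}, and Corollary~\ref{cor:nondeg} with $\cM=\cH$.
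\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rankone}]
By analyticity, a proper subspace of $L$ contains $x(s)$ for only countably many $s$. The class of a saddle connection of $\gamma(s)$ is a non-zero functional on $L$, since $x(s),y(s)\in L$. There are countably many integral classes, so only countably many $\gamma(s)$ have a vertical saddle connection. If $\theta(\gamma')$ vanished identically, then $p(x(s))$ would stay on a line of the symplectic plane $p(L)$, and the $x(s)$ would not span $L$. Thus $\theta(\gamma'(s))\ne0$ for a.e.\ $s$, and $\gamma'(s)$ is horocyclic for a.e.\ $s$ by Lemma~\ref{lem:horo}(iii). Theorems~\ref{thm:B} and~\ref{thm:O} and Corollary~\ref{cor:nondeg} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pert}]
The vector $\gamma'(s_0)$ is horocyclic by Lemma~\ref{lem:horo}. Apply Corollary~\ref{cor:iff}, including its last assertion.
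\end{proof}

\section{Proof of Birkhoff genericity}\label{sec:B}

\subsection{Outline of the proof and a first reduction}
The general scheme is that of \cite{CE} and \cite{FSU}. One shows that limit measures are $P$-invariant, and then controls the mass they give to each affine invariant submanifold $\cN$.

The second step is the difficult one. In \cite{FSU} it rests on a height function built from the linear structure of affine lattices. In a stratum we have the height function of \cite{EMM}, but its contraction inequality is an average over $SL_2(\R)$-orbits, and near $\cN$ it is very sensitive to errors transverse to these orbits. So we apply that inequality only on true horocycles. We show that the curve is exponentially close to horocycles, which lets one horocycle describe it during a whole time window $[n,(1+\kappa)n]$. Chaining such windows gives a dichotomy: an orbit either puts no mass on $\cN$, or approaches $\cN$ exponentially fast.

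We fix a constant $\vep_0\in(0,1)$, depending only on $\cH$, whose value is given in \S\ref{sec:approx}. Call a $C^1$-curve $\gamma$ on a compact interval $I\subset[-1,1]$ \emph{adapted} if, with $w=x'-y$,
\begin{equation}\label{eq:adapted}
\langle x(s),w(s)\rangle=0,\qquad\|w(s)\|_{\gamma(s)}\le\vep_0,\qquad\|y'(s)\|_{\gamma(s)}\le\vep_0\qquad(s\in I).
\end{equation}
An adapted curve has speed at most $3$.

It suffices to prove Theorems~\ref{thm:B} and~\ref{thm:O} for adapted curves. Indeed, let $\gamma'(s_0)$ be horocyclic. A local $C^1$ change of parameter gives $s_0=0$ and $\theta(\gamma')\equiv1$. Then $x'(0)=y_1$, where $y_1=y(q_1)$ for some $q_1\in W^s(\gamma(0))$. Let $\gamma_1(s)$ be the point near $q_1$ with periods $(x(s),y_1/\langle x(s),y_1\rangle)$. For $\gamma_1$ we have $\langle x,w\rangle\equiv0$, and both $w$ and $y'$ vanish at $0$. So $\gamma_1$ is adapted on a small interval about $0$. By (W), $\gamma_1(s)\in W^s(\gamma(s))$ for small $s$. Lemma~\ref{lem:leaf} transfers the conclusions from $\gamma_1$ to $\gamma$. Countably many such intervals cover the horocyclic parameters.

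From now on $\gamma$ is adapted. The next two propositions are proved in \S\ref{sec:approx} and \S\ref{sec:noncon}.

\begin{prop}\label{prop:approx}
For a.e.\ $s\in I$ every limit measure of $\gamma(s)$ is a probability measure. Moreover, up to a null set, $I$ is a countable union of closed sets $E$ with the following property. There are $C>0$ and $\eta\in(0,1)$ such that, in $\cT$,
\begin{equation}\label{eq:shadow}
d\big(a_t\gamma(s'),a_tu_{s'-s}\gamma(s)\big)\le Ce^{-\eta t}
\end{equation}
whenever $t\ge0$, $s\in E$, $s'\in I$ and $|s'-s|\le e^{-(2-\eta)t}$.
\end{prop}

We say that $q$ is \emph{attracted} to $\cN$ if for every compact $K\subset\cH$ there is $\beta>0$ such that $d(a_tq,\cN)\le e^{-\beta t}$ for all large $t$ with $a_tq\in K$. Every point is attracted to $\cH$.

\begin{prop}\label{prop:noncon}
Let $\cN$ be an affine invariant submanifold. For a.e.\ $s\in I$, either $\gamma(s)$ is attracted to $\cN$, or $\mu(\cN)=0$ for every limit measure $\mu$ of $\gamma(s)$.
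\end{prop}

\subsection{Invariance under the horocycle flow}
The next argument goes back to \cite{CE}. A martingale version for homogeneous spaces appears in \cite{SW}. We state it for functions on $\cT$ so that it can be used again in \S\ref{sec:O}.

\begin{prop}\label{prop:inv}
Let $\phi:\cT\to\R$ be bounded and uniformly continuous, let $r\in\R$, and put $\psi=\phi\circ u_r-\phi$. Then $\frac1T\int_0^T\psi(a_t\gamma(s))\,dt\to0$ for a.e.\ $s\in I$.
\end{prop}
\begin{proof}
Fix a set $E$ from Proposition~\ref{prop:approx} and $\vep>0$. Give $I$ normalized Lebesgue measure, and let $\cF_k$ be generated by its partition into $2^k$ equal intervals. With $\tau=\frac12\log2$, put
\[Y_k(s)=\int_{k\tau}^{(k+1)\tau}\psi(a_t\gamma(s))\,dt.\]
Let $t\in[k\tau,(k+1)\tau]$, and let $m$ be a large integer. The image of an atom of $\cF_{k+m}$ under $a_t\gamma$ has diameter at most $12\cdot2^{-m}$. As $\psi$ is uniformly continuous, $|Y_k-\EE(Y_k|\cF_{k+m})|\le\vep$ for all $k$ once $m$ is large.

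Let $Q$ be the atom of $\cF_{k-m}$ containing a point $s\in E$. By \eqref{eq:shadow}, as $k\to\infty$,
\[\psi(a_t\gamma(s'))=\psi\big(u_{e^{2t}(s'-s)}a_t\gamma(s)\big)+o(1)\quad\text{uniformly in }s'\in Q.\]
The mean of the main term over $Q$ is the mean of $\psi$ over a horocycle arc of length at least $2^m|I|$. By the definition of $\psi$, its absolute value is at most $2|r|\|\phi\|_\infty/(2^m|I|)$. So we can fix $m$ such that also $|\EE(Y_k|\cF_{k-m})|\le\vep$ on $E$ for all large $k$.

The functions $D_k=\EE(Y_k|\cF_{k+m})-\EE(Y_k|\cF_{k-m})$, $k\ge m$, are uniformly bounded and have mean zero. Also $D_k$ and $D_l$ are orthogonal when $|k-l|\ge2m$. By the strong law of large numbers for uncorrelated variables, applied in each residue class modulo $2m$, the averages of the $D_k$ tend to $0$ a.e. Hence $\limsup_n|\frac1n\sum_{k<n}Y_k|\le2\vep$ a.e.\ on $E$. Let $\vep\to0$.
\end{proof}

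\subsection{Proof of Theorem~\ref{thm:B} assuming Propositions~\ref{prop:approx} and~\ref{prop:noncon}}\label{sec:proofB}
For each $\cN$ we fix the following data. Take a point $q_0\in\widetilde\cN$, with periods $(x_0,y_0)$, which lies on only one linear piece. Take a relatively compact period chart $\Omega\ni q_0$ such that
\[\Omega\cap\widetilde\cN=\{q\in\Omega:x(q),y(q)\in L\}\]
and this set is connected. Finally take an open set $\Omega'\ni q_0$, with closure in $\Omega$, so small that for $(x,y)\in\Omega'$ the segment from $(x,y)$ to $(x,y_0/\langle x,y_0\rangle)$ stays in $\Omega$.

\begin{lem}\label{lem:ident}
Suppose that $q$ is Birkhoff generic for $\nu_\cN$ and attracted to $\cN$. Then there are $t\ge0$ and $h\in\Gamma$ such that $W^s(ha_tq)$ contains a point of $\Omega\cap\widetilde\cN$ whose imaginary period lies in $\R y_0$. In particular $W^s(q)$ meets $\widetilde\cN$.
\end{lem}
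\begin{proof}
By \eqref{eq:gaps} there are times $t_j\uparrow\infty$, with $\Delta_j=t_{j+1}-t_j=o(t_j)$, and points $q_j\in\Omega'\cap\Gamma a_{t_j}q$, $j\geq1$. Write $q_{j+1}=h_ja_{\Delta_j}q_j$ with $h_j\in\Gamma$, and let $A_j$ be the linear action of $h_j$ on $V$. For large $j$ there are $z_j\in\Omega\cap\widetilde\cN$ with $d(q_j,z_j)\le e^{-\beta t_j}$. Then
\[d(q_{j+1},h_ja_{\Delta_j}z_j)\le e^{2\Delta_j-\beta t_j}\to0.\]
So for large $j$ the map $h_ja_{\Delta_j}$ sends a neighbourhood of $z_j$ in $\Omega\cap\widetilde\cN$ into $\Omega\cap\widetilde\cN$. The real periods of the points of this neighbourhood fill an open subset of $L$. Therefore $A_jL=L$.

Let $b_j=\min_{v\in L}\|x(q_j)-v\|_{q_j}$. Then $b_j\to0$, because $d(q_j,z_j)\to0$. On the other hand $x(q_{j+1})=e^{\Delta_j}A_jx(q_j)$, so for large $j$ inequality \eqref{eq:norm} gives
\[b_{j+1}=\min_{v\in L}e^{\Delta_j}\|x(q_j)-v\|_{a_{\Delta_j}q_j}\ge b_j.\]
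Hence $b_j=0$, that is $x(q_j)\in L$, for large $j$. The point of $\Omega$ with periods $(x(q_j),y_0/\langle x(q_j),y_0\rangle)$ has the required properties. The last assertion follows since $a_t$ and $\Gamma$ permute the stable leaves and preserve $\widetilde\cN$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Apply Proposition~\ref{prop:inv} to rational $r$ and to the lifts of a countable dense subset of $C_c(\cH)$. Together with Proposition~\ref{prop:approx}, it shows that for a.e.\ $s$ all limit measures of $\gamma(s)$ are $P$-invariant probability measures. Fix such an $s$ for which Proposition~\ref{prop:noncon} also holds for each of the countably many $\cN$. Let $\omega\subset\cH$ be the set of accumulation points of $a_t\gamma(s)$ as $t\to\infty$.

By Theorem~\ref{thm:EM}, a limit measure has the form $\mu=\sum c_\cN\nu_\cN$. If $c_\cN>0$, then $\cN\subset\operatorname{supp}\mu\subset\omega$. In that case $\gamma(s)$ is attracted to $\cN$, so also $\omega\subset\cN$. Thus only $\cN=\omega$ can occur, in any limit measure. So $\omega$ is an affine invariant submanifold, $\gamma(s)$ is attracted to it, and $\gamma(s)$ is Birkhoff generic for $\nu_\omega$.

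By Lemma~\ref{lem:ident}, $\omega$ meets $W^s(\gamma(s))$. If an affine invariant submanifold $\cN'$ meets this leaf, then $d(a_t\gamma(s),\cN')\to0$ by Lemma~\ref{lem:leaf}, and so $\omega\subset\cN'$. Hence $\cN(s)=\omega$ has the stated properties.
\end{proof}

\subsection{Height functions}
Call a Borel function $f:\cH\to[1,\infty]$ a \emph{height function} if it has two properties.
\begin{itemize}
\item[(H1)] For each compact subset of $SL_2(\R)$ there is $C$ such that $f(Bq)\le Cf(q)$ for all $B$ in that subset and all $q$.
\item[(H2)] For each $c>0$ and all sufficiently large $t$ there is $b$ such that
\[\int_{-1}^1f(a_tu_rq)\,dr\le cf(q)+b\quad\text{for all }q.\]
\end{itemize}
We need two known examples.

The first is $f_0=\max(1,\sys^{-6/5})$. By work of Eskin--Masur \cite{EMa} and Athreya \cite{A}, in the form given in \cite[\S6]{AG},
\[\int_0^1f_0(a_tu_rq)\,dr\le Ce^{-3t/5}f_0(q)+C\qquad(t\ge0).\]
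Also $\log f_0$ is $\frac65$-Lipschitz. So $f_0$ is a height function.

The second is the function $f_\cN$ which \cite[Proposition 2.13]{EMM} attaches to an affine invariant submanifold $\cN\neq\cH$. It satisfies (H1), and it satisfies (H2) with the average over rotations in place of the integral over $u_r$. For $|r|\le1$, the matrix $u_r$ is a bounded lower triangular matrix times the rotation by $-\arctan r$. The lower triangular factor stays bounded under conjugation by $a_t$, $t\ge0$. So (H2) holds as stated. The function $f_\cN$ has two further properties.
\begin{itemize}
\item[(H3)] It is bounded on compact subsets of $\cH\setminus\cN$, and the closure of each set $\{f_\cN\le\ell\}$ is a compact subset of $\cH\setminus\cN$.
\item[(H4)] For each compact $K\subset\cH$ there are $C,A>0$ with $f_\cN(q)\le C\,d(q,\cN)^{-A}$ on $K$.
\end{itemize}
Property (H3) is part of the proposition just cited. Property (H4) is read off from the formula $f_\cN=s_{\cN,\epsilon}u^{1/2}+\lambda u$ of \cite[Proposition 10.1]{EMM}. There $u$ is bounded on compact sets, and $s_{\cN,\epsilon}(q)$ is the sum of a fixed negative power of the distances from $q$ to the nearby linear pieces of $\cN$. On a compact set the number of these pieces is bounded, and the norm used in \cite{EMM} is comparable to ours.

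The next lemma is a standard consequence of a drift inequality (compare \cite{A}). We include the proof because the dependence on the initial value matters.

\begin{lem}\label{lem:drift}
Let $F_k\ge0$ be adapted to a filtration $(\cF_k)$, and suppose $\EE(F_{k+1}|\cF_k)\le F_k/4+b$ with $b\ge1$. For $\vep\in(0,1)$ put $\ell=4b+8b/\vep$ and $N_m=\#\{0\le k<m:F_k>\ell\}$. Then
\[\mathbb P(N_m\ge\vep m)\le(1+\EE F_0)\,2^{-\vep m/2}.\]
\end{lem}
\begin{proof}
Let $D=4b/\vep$. We always have
\[\EE(F_{k+1}+D|\cF_k)\le(1+\vep/4)(F_k+D)\le2^{\vep/2}(F_k+D).\]
Where $F_k>\ell=4b+2D$, the left side is at most $(F_k+D)/2$. Hence $(F_m+D)2^{N_m-\vep m/2}$ is a supermartingale. Markov's inequality gives the claim.
\end{proof}

\begin{prop}\label{prop:LD}
Let $f$ be a height function. There is $R=R(f)\ge1$, and for each $\vep\in(0,1)$ there are $\ell,c,C>0$, with the following property. Let $J\subset[-1,1]$ be an interval and $\zeta:J\to\cH$ a continuous map such that
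\begin{equation}\label{eq:pseudo}
f(a_t\zeta(s'))\le2f(a_tu_{s'-s}\zeta(s))\quad\text{whenever }t\ge0,\ |s'-s|\le Re^{-2t}.
\end{equation}
Then for every $T>0$,
\[\Big|\Big\{s\in J:\big|\{t\in[0,T]:f(a_t\zeta(s))>\ell\}\big|\ge\vep T\Big\}\Big|\le Ce^{-cT}\sup_Jf\circ\zeta.\]
\end{prop}
\begin{proof}
Let $C_1$ be the constant in (H1) for $\{u_r:|r|\le1\}$. By (H2), choose $\tau>0$ and $b\ge1$ such that $R=e^{2\tau}$ is an integer and
\[2C_1\int_{-1}^1f(a_\tau u_rq)\,dr\le f(q)/4+b.\]
Let $\cF_k$ be generated by the partition of $[-1,1]$ into intervals of length $R^{-k}$. In each atom $Q$ meeting $J$ choose $s_Q\in Q\cap J$, and put $F_k=f(a_{k\tau}\zeta(s_Q))$ on $Q$. Put $F_k=0$ on the other atoms.

Let $Q'\subset Q$ be an atom of $\cF_{k+1}$ meeting $J$, and let $s\in Q'$. By \eqref{eq:pseudo} and (H1),
\[F_{k+1}(s)\le2f\big(a_{(k+1)\tau}u_{s_{Q'}-s_Q}\zeta(s_Q)\big)\le2C_1f\big(a_\tau u_{R^k(s-s_Q)}a_{k\tau}\zeta(s_Q)\big).\]
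The resulting bound on $F_{k+1}$ holds trivially on the rest of $Q$. Averaging over $Q$ gives $\EE(F_{k+1}|\cF_k)\le F_k/4+b$.

By \eqref{eq:pseudo} and (H1) again, $f(a_t\zeta(s))\le C_2F_k(s)$ for $s\in J$ and $k\tau\le t\le(k+1)\tau$, where $C_2$ depends only on $f$. For $T\ge\tau$ apply Lemma~\ref{lem:drift} with $\vep/2$ and $m=\lceil T/\tau\rceil\le2T/\tau$, and multiply its level by $C_2$. For $T<\tau$ the claim holds once $C$ is large, since $f\ge1$.
\end{proof}

\subsection{Approximation by horocycles}\label{sec:approx}
We set $\vep_0=1/(16R(f_0)^3)$.

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
\textbf{Step 1: A comparison inequality.}
Let $R\ge1$, $t\ge0$ and $s,s'\in I$ with $|s'-s|\le Re^{-2t}$. As $\sigma$ runs from $s$ to $s'$, the path $a_tu_{s'-\sigma}\gamma(\sigma)$ joins $a_tu_{s'-s}\gamma(s)$ to $a_t\gamma(s')$. Its velocity is the image, under $u_{e^{2t}(s'-\sigma)}$, of the vector $(e^tw(\sigma),e^{-t}y'(\sigma))$ at $a_t\gamma(\sigma)$. By \eqref{eq:adapted} and \eqref{eq:norm}, this vector has norm at most $\vep_0(e^{2t}\rho_t(\gamma(\sigma))+1)$. The unipotent element is $4R^2$-Lipschitz. Hence
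\begin{equation}\label{eq:compare}
d\big(a_t\gamma(s'),a_tu_{s'-s}\gamma(s)\big)\le4R^3\vep_0\Big(\sup_{\sigma\in[s,s']}\rho_t(\gamma(\sigma))+e^{-2t}\Big).
\end{equation}

\textbf{Step 2: No escape of mass.}
For $R=R(f_0)$ the right side of \eqref{eq:compare} is at most $\frac12$. As $e^{3/5}<2$, the curve $\gamma$ satisfies \eqref{eq:pseudo} for $f_0$. Apply Proposition~\ref{prop:LD} with integer $T$, and then the Borel--Cantelli lemma. For each $\vep$ we get a compact set outside which, for a.e.\ $s$, the orbit of $\gamma(s)$ spends a set of times of upper density at most $\vep$. This proves the first assertion.

\textbf{Step 3: Exponential decay of $\rho_t$.}
Suppose that all limit measures of $\gamma(s)$ are probability measures. We claim that
\begin{equation}\label{eq:expdecay}
\limsup_{t\to\infty}\frac1t\log\sup_{|s'-s|\le e^{-2t}}\rho_t(\gamma(s'))<0.
\end{equation}
If not, there are $t_k\to\infty$ and $s_k$ with $|s_k-s|\le e^{-2t_k}$ such that $t_k^{-1}\log\rho_{t_k}(\gamma(s_k))\to0$. We have $d(a_t\gamma(s_k),a_t\gamma(s))\le3e^{2(t-t_k)}$. So, along a subsequence, the measures $t_k^{-1}\int_0^{t_k}\delta_{a_t\gamma(s_k)}dt$ converge to a limit measure $\mu$ of $\gamma(s)$.

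Fix $T>0$. Cut $[0,t]$ into blocks of length $T$, use \eqref{eq:rho}, and average over the position of the first cut. This gives
\[\log\rho_t(q)\le\frac1T\int_0^{t-T}\log\rho_T(a_\tau q)\,d\tau\le\frac1T\int_0^{t-T}\big(\rho_T(a_\tau q)-1\big)\,d\tau.\]
Take $q=\gamma(s_k)$ and $t=t_k$, divide by $t_k$, and pass to the limit. Since $\rho_T$ is bounded and continuous, we obtain $\int\rho_T\,d\mu\ge1$ for every $T$. But $\mu$ is an $a_t$-invariant probability measure, so $\mu$-a.e.\ point is recurrent, and $\int\rho_T\,d\mu\to0$ by \eqref{eq:rho}. This contradiction proves \eqref{eq:expdecay}.

\textbf{Step 4: Conclusion.}
For integers $m\ge1$ consider the closed sets
\[E_m=\big\{s\in I:\rho_t(\gamma(s'))\le me^{-t/m}\text{ whenever }t\ge0,\ s'\in I,\ |s'-s|\le e^{-t}\big\}.\]
Since $\rho_t\le\rho_{t/2}\le1$, Steps 2 and 3 show that they cover almost all of $I$. For $s\in E_m$, use \eqref{eq:compare} with $\eta=1/(4m)$ and $R=e^{\eta t}$. This gives \eqref{eq:shadow} with $C=8m$.
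\end{proof}

\subsection{Non-concentration on affine invariant submanifolds}\label{sec:noncon}
\begin{proof}[Proof of Proposition~\ref{prop:noncon}]
We may assume that $\cN\ne\cH$. Let $f=f_\cN$. Fix $E$ and $\eta$ as in Proposition~\ref{prop:approx}, and put $\kappa=\eta/2$. Since $(2-\eta)(1+\kappa)\le2$, inequality \eqref{eq:shadow} applies whenever $s\in E$, $|s'-s|\le e^{-2n}$ and $t\in[n,(1+\kappa)n]$.

\textbf{Step 1: One window.}
We claim that for each $\vep\in(0,1)$ there are $\beta_\vep>0$ and a compact set $K_\vep\subset\cH\setminus\cN$ such that, for a.e.\ $s\in E$ and all large integers $n$,
\begin{equation}\label{eq:window}
f(a_n\gamma(s))\le e^{\beta_\vep n}\ \Longrightarrow\ \big|\{t\in[n,(1+\kappa)n]:a_t\gamma(s)\notin K_\vep\}\big|\le\vep\kappa n.
\end{equation}
Take $\ell$ and $c$ from Proposition~\ref{prop:LD}, and put $\beta_\vep=c\kappa/2$. By (H3), the closure of $\{f\le\ell\}$ has a compact neighbourhood $K_\vep\subset\cH\setminus\cN$.

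Cover $I$ by $O(e^{2n})$ intervals of length $e^{-2n}$. Suppose that one of them, $Q$, contains a point $s_Q\in E$ for which $z=a_n\gamma(s_Q)$ satisfies $f(z)\le e^{\beta_\vep n}$. The horocycle $\zeta(r)=u_rz$, $|r|\le1$, satisfies \eqref{eq:pseudo}. By Proposition~\ref{prop:LD} with $T=\kappa n$, we have
\[\big|\{t\in[0,\kappa n]:f(a_tu_rz)>\ell\}\big|<\vep\kappa n\]
for all $r\in[-1,1]$ outside a set of measure $O(e^{-c\kappa n/2})$. For $s\in Q\cap I$ and $r=e^{2n}(s-s_Q)$, inequality \eqref{eq:shadow} gives
\[d(a_{n+t}\gamma(s),a_tu_rz)\le Ce^{-\eta n}\qquad(0\le t\le\kappa n).\]
So for large $n$ we have $a_{n+t}\gamma(s)\in K_\vep$ whenever $f(a_tu_rz)\le\ell$. Summing over $Q$, the set of $s\in E$ which violate \eqref{eq:window} at time $n$ has measure $O(e^{-c\kappa n/2})$. The Borel--Cantelli lemma proves the claim.

\textbf{Step 2: Chaining the windows.}
Fix $s\in E$ for which the claim holds for all rational $\vep$, and put $\beta=\beta_{1/4}$. If $f(a_n\gamma(s))>e^{\beta n}$ for all large $n$, then $\gamma(s)$ is attracted to $\cN$, by (H1) and (H4).

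Otherwise take a large $n_1$ with $f(a_{n_1}\gamma(s))\le e^{\beta n_1}$. By \eqref{eq:window}, the orbit visits $K_{1/4}$ at some time $t\in[(1+\kappa/2)n_1+1,(1+\kappa)n_1]$. Put $n_2=\lfloor t\rfloor$. By (H1) and (H3), $f(a_{n_2}\gamma(s))\le A_0$ for a constant $A_0$ which does not depend on $n_1$. If $n_1$ was large enough, then $A_0\le e^{\beta n_2}$ and the step can be repeated. We obtain integers $n_j$ with
\[(1+\kappa/2)n_j\le n_{j+1}\le(1+\kappa)n_j,\qquad f(a_{n_j}\gamma(s))\le A_0\quad(j\ge2).\]

Now let $\vep\in(0,1)$ be any rational number. For large $j$ the hypothesis of \eqref{eq:window} holds at $n_j$. So during $[n_j,n_{j+1}]$ the orbit spends time at most $\vep\kappa n_j\le2\vep(n_{j+1}-n_j)$ outside $K_\vep$. As $n_{j+1}\le2n_j$, the set of times spent outside $K_\vep$ has upper density at most $4\vep$. Every limit measure $\mu$ therefore has $\mu(K_\vep)\ge1-4\vep$, and so $\mu(\cN)\le4\vep$. Hence $\mu(\cN)=0$.
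\end{proof}

\section{Proof of Oseledets genericity}\label{sec:O}

\subsection{Outline of the proof}
The upper bound follows from Birkhoff genericity. For the lower bound we lift the curve to a projective bundle and show that its limit measures there are $P$-invariant. We then use the following theorem of Bonatti, Eskin and Wilkinson \cite{BEW}.

\begin{thm}\label{thm:BEW}
Let $SL_2(\R)$ act linearly on a continuous normed vector bundle $\cV$, preserving an ergodic probability measure $\nu$ on the base. Suppose that the operator norms of $a_t$, $|t|\le1$, are bounded, and that $\cV$ is \emph{irreducible}: it has no proper non-zero $\nu$-measurable invariant subbundle. Then every $P$-invariant probability measure on $\mathbb P(\cV)$ projecting to $\nu$ is carried by the projectivized top Oseledets subbundle.
\end{thm}

The irreducible bundles come from the computation of algebraic hulls by Eskin, Filip and Wright, which was already used for flat subbundles in \cite[Theorem 2.7]{FSU}. Over an affine invariant submanifold there is an $SL_2(\R)$-invariant splitting
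\[H^1=\cE_0\oplus\cE_1\oplus\cE_2.\]
Here $\cE_0$ is spanned by $p(x)$ and $p(y)$, $\cE_1$ is its symplectic complement in $p(L)$, and $\cE_2$ is the symplectic complement of $p(L)$. The splitting is Hodge orthogonal, and $\cE_2$ is flat with semisimple monodromy \cite{AEM,Fi}. The \emph{algebraic hull} of a bundle preserves every measurable invariant subbundle of its exterior powers. The following is contained in \cite[Theorems 1.1 and 1.2]{EFW}.

\begin{thm}\label{thm:EFW}
The algebraic hull of $\cE_1$ is the full symplectic group. The algebraic hull of $\cE_2$ is the Zariski closure of its monodromy group.
\end{thm}

Proposition~\ref{prop:inv} handles vectors which are constant along the curve, while $\cE_1$ is in general not flat. We get around this by sliding along stable leaves until the line $\R y$ is constant, and then wedging with $p(y)$.

\subsection{Proof of Theorem~\ref{thm:O}}
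\noindent\textbf{Step 0: Set-up.}
We may assume that $\gamma$ is adapted. By countability we may restrict to the parameters with $\cN(s)=\cN$, for a fixed $\cN$. Let $\Omega$, $L$, $y_0$ be as in \S\ref{sec:proofB}. We saw there that Lemma~\ref{lem:ident} applies to $\gamma(s)$ for almost all these $s$. As $\Gamma$ is countable, we may restrict further to parameters with the same $h$, and replace $\gamma$ by $h\gamma$. Thus for each remaining $s$ there are a time $t(s)$ and a point
\begin{equation}\label{eq:q}
q\in W^s(a_{t(s)}\gamma(s))\cap\Omega\cap\widetilde\cN\quad\text{with}\quad y(q)\in\R y_0.
\end{equation}
By Lemma~\ref{lem:leaf}, $q$ is Birkhoff generic for $\nu_\cN$, and it suffices to show that $q$ is Oseledets generic.

Let $\Gamma'\subset\Gamma$ be a torsion-free subgroup of finite index. Let $\cN'\subset\cT/\Gamma'$ be the affine invariant submanifold above $\cN$ which contains the image of $\Omega\cap\widetilde\cN$, and let $\nu'$ be its affine measure. A limit measure of $q$ in $\cT/\Gamma'$ is carried by $\cN'$ and projects to $\nu_\cN$. So it is absolutely continuous with respect to $\nu'$, and equals $\nu'$ by ergodicity. Bundles over $\cN'$ are understood on the manifold of which $\cN'$ is the properly immersed image. The immersion is injective off a null set.

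\medskip\noindent\textbf{Step 1: Upper bound.}
For fixed $T$ the function $\log\Lambda_k(T,\cdot)$ is bounded and continuous on $\cH$. Submultiplicativity gives
\[\log\Lambda_k(t,q)\le\frac1T\int_0^t\log\Lambda_k(T,a_\tau q)\,d\tau+O(T).\]
By Birkhoff genericity, $\limsup_t\frac1t\log\Lambda_k(t,q)\le\frac1T\int\log\Lambda_k(T,\cdot)\,d\nu_\cN$. As $T\to\infty$, the right side tends to $\lambda_1+\dots+\lambda_k$.

\medskip\noindent\textbf{Step 2: Constant vectors for irreducible subbundles.}
Let $\cE$ be $\cE_1$ or $\cE_2$, and let $1\le k\le\frac12\dim\cE$. Write $\lambda(\cE,k)$ for the sum of the $k$ largest exponents of $\cE$. We construct a continuous irreducible invariant subbundle $\cV\subset\bigwedge^k\cE$ with top exponent $\lambda(\cE,k)$. We also construct a vector $\xi\in\bigwedge^{k+1}H^1$, independent of $s$, such that for every $q$ as in \eqref{eq:q}
\begin{equation}\label{eq:xi}
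\xi=p(y_0)\wedge\xi_q\quad\text{for some }0\ne\xi_q\in\cV(q).
\end{equation}

Let $\cE=\cE_2$. Then $\bigwedge^k\cE_2$ is a direct sum of flat subbundles with irreducible monodromy. They are irreducible by Theorem~\ref{thm:EFW}. Let $\cV$ be one with the largest top exponent. It is constant on $\Omega\cap\widetilde\cN$, and we take $\xi=p(y_0)\wedge\xi'$ for any non-zero $\xi'$ in it.

Let $\cE=\cE_1$. Let $\cV$ be spanned by the products $v_1\wedge\dots\wedge v_k$, where $v_1,\dots,v_k$ span an isotropic subspace of $\cE_1$. This is an irreducible representation of the symplectic group, so $\cV$ is irreducible by Theorem~\ref{thm:EFW}. Its top exponent is $\lambda(\cE_1,k)$. Indeed, the Oseledets spaces of the positive exponents, together with a Lagrangian subspace of the zero exponent space, span a Lagrangian subspace of $\cE_1$.

Choose $v_1,\dots,v_k\in p(L)$ such that $p(y_0),v_1,\dots,v_k$ is a basis of an isotropic subspace, and put $\xi=p(y_0)\wedge v_1\wedge\dots\wedge v_k$. For $q$ as in \eqref{eq:q}, the symplectic orthogonal of $p(y_0)$ in $p(L)$ is $\R p(y_0)\oplus\cE_1(q)$. The components $v_i'$ of the $v_i$ in $\cE_1(q)$ are independent and span an isotropic subspace. So \eqref{eq:xi} holds with $\xi_q=v_1'\wedge\dots\wedge v_k'$.

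\medskip\noindent\textbf{Step 3: Growth of these vectors.}
Let
\[X=\Big(\cT\times\mathbb P\big(\textstyle\bigwedge^{k+1}H^1\big)\Big)/\Gamma',\]
with $SL_2(\R)$ acting on the first factor. If $\phi\in C_c(X)$, then $\phi(\cdot,[\xi])$ is bounded and uniformly continuous on $\cT$, because $\Gamma'$ acts on $\cT$ by isometries and the projective space is compact. Apply Proposition~\ref{prop:inv} to a countable dense set of such $\phi$ and to rational $r$. For a.e.\ $s$, every limit measure of $(\gamma(s),[\xi])$ in $X$ is then $P$-invariant. By Lemma~\ref{lem:leaf}, the point $(q,[\xi])$ has the same limit measures. By Step 0, they are probability measures projecting to $\nu'$.

Let $Z\subset X$ consist of the points $(z,[p(y(z))\wedge\chi])$ with $z\in\cN'$ and $0\ne\chi\in\cV(z)$. This set is closed, and it contains $(q,[\xi])$ by \eqref{eq:xi}. The group $P$ preserves the line $\R y$. Hence $Z$ is $P$-invariant, and over a set of full $\nu'$-measure it is identified $P$-equivariantly with $\mathbb P(\cV)$. So each limit measure $\hat\mu$ of $(q,[\xi])$ is a $P$-invariant probability measure on $\mathbb P(\cV)$ above $\nu'$. By Theorem~\ref{thm:BEW}, it is carried by the top Oseledets subbundle.

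The function $\Phi(z,[\xi'])=\log(\|\xi'\|^H_{a_1z}/\|\xi'\|^H_z)$ is bounded and continuous on $X$. We have $\|p(y(z))\|^H_{a_tz}=e^t\|p(y(z))\|^H_z$, and $\cE_0$ is Hodge orthogonal to $\cE$. So on $Z$
\[\Phi=1+\log\big(\|\chi\|^H_{a_1z}/\|\chi\|^H_z\big).\]
The ergodic theorem now gives $\int\Phi\,d\hat\mu=1+\lambda(\cE,k)$ for every limit measure $\hat\mu$. Since
\[\log\|\xi\|^H_{a_tq}=\int_0^t\Phi(a_\tau q,[\xi])\,d\tau+O(1),\]
we get $\frac1t\log\|\xi\|^H_{a_tq}\to1+\lambda(\cE,k)$. By \eqref{eq:xi}, this means that
\begin{equation}\label{eq:growth}
\lim_{t\to\infty}\tfrac1t\log\|\xi_q\|^H_{a_tq}=\lambda(\cE,k).
\end{equation}

\medskip\noindent\textbf{Step 4: Lower bound.}
Let $1\le k\le g$. There are $i\le\frac12\dim\cE_1$ and $j\le\frac12\dim\cE_2$, with $i+j=k-1$, such that
\[\lambda_1+\dots+\lambda_k=1+\lambda(\cE_1,i)+\lambda(\cE_2,j).\]
Let $\xi_q^{(1)}\in\bigwedge^i\cE_1(q)$ and $\xi_q^{(2)}\in\bigwedge^j\cE_2(q)$ be the vectors of Step 2. When $i$ or $j$ is zero, the corresponding term and factor are omitted. By Hodge orthogonality, the norm of $p(y_0)\wedge\xi_q^{(1)}\wedge\xi_q^{(2)}$ at $a_tq$ is the product of the norms of its factors. So \eqref{eq:growth} gives
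\[\liminf_{t\to\infty}\tfrac1t\log\Lambda_k(t,q)\ge\lambda_1+\dots+\lambda_k.\]
Together with Step 1, this proves Theorem~\ref{thm:O}.\qed

\end{document}
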